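\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\HM}{\mathcal{HM}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}

\title{Optimal packings of Hamilton cycles throughout the hypercube process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We add the edges of the hypercube $\cQ^n$ one at a time, in a uniformly random order, and prove that with high probability every graph $G$ in this process contains $\lfloor\delta(G)/2\rfloor$ edge-disjoint Hamilton cycles, together with a further perfect matching if $\delta(G)$ is odd. This extends the hitting time theorem of Condon, Espuny D\'iaz, Gir\~ao, K\"uhn and Osthus from constant minimum degree to the whole process, and proves an exact form of one of their conjectures. We obtain the corresponding result for directed Hamilton cycles as well. The proofs rest on two further theorems. The first concerns all supergraphs of $\cQ^n_p$ at once and is asymptotically optimal in both of its parameters. The second is deterministic, and gives optimal packings in hypercubes with a locally sparse set of faulty edges.
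\end{abstract}

\maketitle

\section{Introduction}

The \emph{hypercube} $\cQ^n$ has vertex set $\{0,1\}^n$, and its edges are the pairs of vertices at Hamming distance one. Its edge set can be split into $\lfloor n/2\rfloor$ Hamilton cycles and, when $n$ is odd, a perfect matching \cite{ABS,AuS}. This paper determines how much of such a decomposition can be recovered after any number of random edges have been deleted.

Following \cite{CEGKO}, we say that a graph has property $\HM k$ if it contains $\lfloor k/2\rfloor$ Hamilton cycles and $k-2\lfloor k/2\rfloor$ perfect matchings, no two of which share an edge. This requires minimum degree at least $k$.

\subsection{Packing Hamilton cycles in random graphs}

Given a graph $\Gamma$, the \emph{$\Gamma$-process} $G_0\subseteq G_1\subseteq\ldots$ starts with the empty graph on $V(\Gamma)$ and adds the edges of $\Gamma$ in a uniformly random order. The \emph{hitting time} of an increasing property is the first $t$ for which $G_t$ has it. For the $K_n$-process, Ajtai, Koml\'os and Szemer\'edi \cite{AKS} and Bollob\'as \cite{B84} showed that the hitting times of Hamiltonicity and of minimum degree $2$ agree asymptotically almost surely (a.a.s.). Bollob\'as and Frieze \cite{BF} extended this to any fixed number of cycles. Later, work of Knox, K\"uhn and Osthus \cite{KKO}, Krivelevich and Samotij \cite{KS} and K\"uhn and Osthus \cite{KO} established that $G_{n,p}$ a.a.s.\ has $\lfloor\delta(G_{n,p})/2\rfloor$ edge-disjoint Hamilton cycles for every $p$. For digraphs, the hitting time of a Hamilton cycle was found by Frieze \cite{Fr}, and approximate packings by Ferber, Kronenberg and Long \cite{FKL}.

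\subsection{Hitting time results in the hypercube}

Let $\cQ^n_p$ be obtained by keeping each edge of $\cQ^n$ independently with probability $p$. Bollob\'as \cite{B90} proved that the $\cQ^n$-process a.a.s.\ has a perfect matching as soon as it has no isolated vertex. Condon, Espuny D\'iaz, Gir\~ao, K\"uhn and Osthus \cite[Theorem~1.5]{CEGKO} proved that, for each \emph{fixed} $k$, the hitting times of $\HM k$ and of minimum degree $k$ a.a.s.\ coincide. Long cycles in much sparser random subgraphs have since been found by Anastos, Diskin, Erde, Kang, Krivelevich and Lichev \cite{ADEKKL} and by Anastos \cite{An}.

The authors of \cite{CEGKO} asked whether $k$ may grow with $n$. They also conjectured that, for fixed $p>1/2$ and $\eta>0$, a.a.s.\ $\cQ^n_p$ has $(1/2-\eta)\delta(\cQ^n_p)$ edge-disjoint Hamilton cycles \cite[Conjecture~1.6]{CEGKO}. Our main result covers every possible value of $k$.

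\begin{theorem}\label{thm:hit}
A.a.s.\ every graph $G_t$ of the $\cQ^n$-process has property $\HM\delta(G_t)$. Equivalently, a.a.s.\ the hitting times of $\HM k$ and of minimum degree $k$ coincide for all $k\in[n]$ simultaneously.
\end{theorem}

Hence, for every $p=p(n)\in[0,1]$, a.a.s.\ $\cQ^n_p$ has $\lfloor\delta(\cQ^n_p)/2\rfloor$ edge-disjoint Hamilton cycles, which proves the conjecture with no error term. Near the end of the process, Theorem~\ref{thm:hit} becomes a decomposition result: when $\delta(G_t)=n-1$, the unused edges form a matching.

Let $\vec\cQ^n$ be the digraph in which each edge of $\cQ^n$ is replaced by two opposite arcs, and let $\delta^0$ denote the minimum over all indegrees and outdegrees. To our knowledge, the following hitting time result is new even for one cycle.

\begin{theorem}\label{thm:dir}
A.a.s.\ every digraph $D_t$ of the $\vec\cQ^n$-process contains $\delta^0(D_t)$ arc-disjoint directed Hamilton cycles.
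\end{theorem}

\subsection{Randomly perturbed graphs}

The hitting time theorem in \cite{CEGKO} is derived from a perturbation result \cite[Theorem~1.8]{CEGKO}: for fixed $k\geq2$ and some $p$ slightly below $1/2$, a.a.s.\ every $H$ with $\cQ^n_p\subseteq H\subseteq\cQ^n$ and $\delta(H)\geq k$ has property $\HM k$. We extend this in both $k$ and $p$.

\begin{theorem}\label{thm:pert}
Fix $\eps>0$, let $p=p(n)\in[0,1]$ and let $G\sim\cQ^n_p$. With probability $1-e^{-\Omega(n)}$, uniformly in $p$, the following holds for every graph $H$ with $G\subseteq H\subseteq\cQ^n$ and every positive integer
\[k\leq\min\{\delta(H),\ pn-n/\log^6n\}.\]
If $k\geq\sqrt n$ or $p\geq1-1/\sqrt2+\eps$, then $H$ has property $\HM k$.
\end{theorem}

In particular, for fixed $\alpha,p>0$, a.a.s.\ the union of $\cQ^n_p$ with \emph{any} spanning subgraph of $\cQ^n$ of minimum degree at least $\alpha n$ has linearly many edge-disjoint Hamilton cycles. For one cycle, this was asked in \cite[Section~1.5]{CEGKO}.

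The constant $1-1/\sqrt2$ is optimal. For smaller fixed $p$, a.a.s.\ $G$ has two isolated vertices at distance two. Delete from $\cQ^n$ all edges at these vertices, except those of the $4$-cycle through both. The result contains $G$, has minimum degree $2$, and is not Hamiltonian.

The term $pn$ is also optimal. Let $p$ be fixed, let $(p+\eps)n\leq k\leq n-2$, and fix a vertex $v$. A.a.s.\ we can delete from $\cQ^n$, at each neighbour of $v$, exactly $n-k$ edges which avoid $v$ and are not in $G$. The result has minimum degree $k$, but a $k$-factor would have to use all $n$ edges at $v$.

\subsection{Faulty hypercubes}

Theorem~\ref{thm:pert} says nothing once $k>n-n/\log^6n$. In that range we use a deterministic result. Chan and Lee \cite{CL} showed that $\cQ^n$ stays Hamiltonian after the deletion of $2n-5$ edges, provided that all degrees remain at least $2$. We allow exponentially many faulty edges, as long as they are spread out, and obtain an optimal packing.

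\begin{theorem}\label{thm:fault}
Let $n$ be sufficiently large, and let $F\subseteq\cQ^n$ have at most $n/\log^3n$ edges in each ball of radius $30\log n$. Then $\cQ^n\setminus F$ has property $\HM(n-\Delta(F))$.
\end{theorem}

The bound $n/\log^3n$ cannot be raised to $n$: take for $F$ a matching of size $n$ which covers the neighbours of a vertex but not the vertex itself. We do not know whether it can be raised to $\Omega(n)$.

\subsection{Organisation of the paper}

Section~\ref{sec:outline} sketches the proofs. Sections~\ref{sec:notation}--\ref{sec:aux} contain notation, tools and auxiliary results. In Section~\ref{sec:virtual} we build an approximate packing, which we correct in Section~\ref{sec:pert} to prove Theorem~\ref{thm:pert}. Theorem~\ref{thm:fault} is proved in Section~\ref{sec:fault}, and Theorems~\ref{thm:hit} and~\ref{thm:dir} in Section~\ref{sec:hit}.

\section{Outline of the main proofs}\label{sec:outline}

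We regard a Hamilton cycle as a pair of perfect matchings, and we construct all $k$ matchings at once.

\subsection{Virtual edges}

For Theorem~\ref{thm:pert}, we first allow the matchings to contain \emph{virtual} edges. These join nearby vertices but need not belong to the graph. (Matchings which use non-edges of the cube also appear in work of Fink \cite{Fi}.) We split $E(\cQ^n)$ into subcubes of polylogarithmic dimension and pack matchings in each independently. We then combine these matchings according to a Hamilton decomposition of a smaller cube, which forces all cycles to be long. A similar device is used for random digraphs in \cite{FKL}. The outcome is a family of Hamilton cycles with only $n\log^{O(1)}n$ virtual edges in each ball of constant radius.

\subsection{Removing virtual edges}

A virtual edge can be removed by a \emph{gadget} of constant size. Some pairs of vertices have no gadget, but any $n^{0.3}$ disjoint pairs in a ball have $n^{1.2}$ edge-disjoint gadgets between them, which is more than we can ever use up. So it is enough to move the ends of each virtual edge away from a small exceptional set, and this can be done greedily.

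\subsection{The end of the process}

In Theorem~\ref{thm:fault}, a vertex may have just one edge to spare. We therefore start with a colouring of all of $\cQ^n$ and repeatedly swap the colours on $4$-cycles, first to remove the faulty edges from the matchings and then to join up cycles. Such swaps are standard in Hamilton decompositions of products, and Casselgren, Markstr\"om and Pham \cite{CMP} used them to extend sparse partial edge-colourings of $\cQ^n$.

We use no result of \cite{CEGKO}, but we borrow two of its ideas: that atypical vertices cannot accumulate in a small ball, and that hitting times follow from a statement about all supergraphs.

\section{Notation}\label{sec:notation}

\textbf{Asymptotics.} Throughout, $n$ is large and logarithms are in base $2$. We write $\tO(f)$ for a quantity bounded by $f\log^{O(1)}n$. Set
\[\sigma:=\log^{-6}n,\qquad m:=2\lceil\log^{60}n\rceil,\qquad\eta:=2^{-\log^2n}.\]

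\textbf{Hypercubes.} We identify $V(\cQ^n)$ with $\mathbb F_2^n$ and call the unit vectors \emph{directions}. A vertex is \emph{even} or \emph{odd} according to its weight. Distances and balls $B(x,r)$ are taken in $\cQ^n$. For a set $D$ of directions, a \emph{$D$-fibre} is the subcube induced by a coset of the span of $D$. A \emph{square} is a $4$-cycle of $\cQ^n$.

\textbf{Matchings.} Let $\cK$ be the complete bipartite graph between the even and the odd vertices. The \emph{length} of an edge of $\cK$ is the distance between its ends. For a perfect matching $M$ of $\cK$, we write $M(x)$ for the partner of $x$. An \emph{exchange} replaces edges $xy,x'y'\in M$, where $x,x'$ are even, by $xy',x'y$. The union of two perfect matchings $M,M'$ consists of cycles, a common edge counting as a cycle of length two. An exchange of edges on different cycles of $M\cup M'$ merges these two cycles and leaves the others unchanged.

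\section{Probabilistic tools}

We use the following standard inequalities of Chernoff and Hoeffding.

\begin{lemma}\label{lem:conc}
Let $X_1,\dots,X_N$ be independent Bernoulli variables and let $\mu:=\sum_i\mathbb E[X_i]$.
\begin{enumerate}[label=$(\mathrm{\roman*})$]
\item For $0<\gamma<1$, we have $\mathbb P[\sum_iX_i\leq(1-\gamma)\mu]\leq e^{-\gamma^2\mu/2}$.
\item For real $a_i$ and $t>0$, we have $\mathbb P[|\sum_ia_i(X_i-\mathbb E[X_i])|\geq t]\leq2\exp(-2t^2/\sum_ia_i^2)$.
\end{enumerate}
\end{lemma}

We also need a consequence of the local lemma.

\begin{lemma}[Alon \cite{Al}]\label{lem:alon}
If the vertices of a graph of maximum degree at most $\Delta\geq1$ are partitioned into sets of size at least $25\Delta$, then some independent set meets every part.
\end{lemma}

\section{Auxiliary results}\label{sec:aux}

\subsection{Decomposing cubes and merging cycles}

\begin{theorem}[\cite{ABS,AuS}; Stong \cite{St}]\label{thm:dec}
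For every $s$, the cube $\cQ^s$ has property $\HM s$. For $s\geq4$, the digraph $\vec\cQ^s$ decomposes into $s$ directed Hamilton cycles.
\end{theorem}

Let $D$ be a set of directions of even size at least $4$. Decompose one $D$-fibre into Hamilton cycles, split each cycle into two perfect matchings, and copy the result to all $D$-fibres. This is the \emph{standard colouring} of the edges with directions in $D$. Each of its $|D|$ colours is a perfect matching of the whole cube, invariant under translation by directions outside $D$. The colours come in pairs, called \emph{mates}. Two mates form a Hamilton cycle in each $D$-fibre, which we call a \emph{basic cycle}.

\begin{lemma}\label{lem:merge}
Let $M,M'$ be perfect matchings of $\cK$. Let $\mathcal S$ be a family of vertex-disjoint squares, each having two opposite edges in $M$ or two opposite edges in $M'$. If $M\cup M'\cup\bigcup\mathcal S$ is connected, then exchanges along some of these squares turn $M\cup M'$ into a Hamilton cycle.
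\end{lemma}

\begin{proof}
Consider the squares in turn, and perform the exchange whenever the two edges lie on different cycles. Cycles are only ever merged, so in the end each square, and each original cycle, has all its vertices on one cycle. By connectivity, only one cycle remains.
\end{proof}

\subsection{Matchings in small random cubes}

The next lemma is the usual argument that expansion yields short augmenting paths; see, for example, \cite{Mo}.

\begin{lemma}\label{lem:aug}
If a matching $M$ of $\cQ^s$ misses $2t$ vertices, then some perfect matching of $\cQ^s$ has $O(s^2t)$ edges outside $M$.
\end{lemma}

\begin{proof}
It suffices to find an augmenting path of length at most $4s^2+2$ when $t>0$. Suppose there is none. Direct the edges of $M$ from odd to even, and all others from even to odd. Let $S_i$ be the set of even vertices reachable from an uncovered even vertex in at most $2i$ steps. Every vertex of $X_i:=S_i\cup N(S_i)$ is reachable in at most $2i+1$ steps. For $i\leq s^2$, the set $N(S_i)$ is therefore covered by $M$, and so $|S_{i+1}|\geq|N(S_i)|$.

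Exactly $s(|N(S_i)|-|S_i|)$ edges leave $X_i$. If $|X_i|\leq2^{s-1}$, this number is at least $|X_i|$ by Harper's edge-isoperimetric inequality \cite{Ha}, and hence $|S_{i+1}|\geq(1+1/s)|S_i|$. It follows that $|X_i|>2^{s-1}$ for some $i\leq s^2$. Symmetrically, more than half of the vertices can reach an uncovered odd vertex in at most $2s^2+1$ steps. These two sets meet, which gives the required path.
\end{proof}

\begin{lemma}\label{lem:cell}
Let $p\geq\sigma$, $d:=\lfloor(p-\sigma/2)m\rfloor$, $s\in\{m,m+1\}$ and $J\sim\cQ^s_p$. One can choose random perfect matchings $M_1,\dots,M_d$ of $\cQ^s$ and disjoint sets $R_i\subseteq M_i\cap E(J)$ such that
\begin{enumerate}[label=$(\mathrm{M}\arabic*)$]
\item each vertex lies in an edge of $\bigcup_i(M_i\setminus R_i)$ with probability at most $\eta$, and
\item for every edge $e$ and every $i$, each of the events $e\in R_i$ and $e\in E(J)\setminus\bigcup_jR_j$ has probability at least $1/(2m)$.
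\end{enumerate}
\end{lemma}

\begin{proof}
The \emph{degree} of an edge-weighting at a vertex is the total weight of the edges at that vertex. Let $\Pi$ be the orthogonal projection of $\mathbb R^{E(\cQ^s)}$ onto the span of the indicator vectors of the $2^s$ stars. Its trace is at most $2^s$, so edge-transitivity gives $\sum_f\Pi_{ef}^2=\Pi_{ee}\leq2/s$ for every edge $e$. Let $\zeta:=\Pi(\mathbf 1_J-p\mathbf 1)$. The degree of $\zeta$ at $x$ is $d_J(x)-ps$.

Put $\tau:=\sigma^4/20$. The ends of an edge $e$ are joined by $s-1$ edge-disjoint paths of length three; let $N_e$ be the number of these that lie in $J$. Call $e$ \emph{good} if $|\zeta_e|\leq\tau$ and $N_e\geq p^3s/2$. By Lemma~\ref{lem:conc}, this fails with probability at most $3e^{-\tau^2s}$. Let $U$ be the set of ends of edges which are not good.

Start with the weighting $\mathbf 1_J$. For each good $e$ and each of its $N_e$ paths, subtract $\zeta_e/N_e$ from the two outer edges and add it to the middle edge. This lowers the degree at both ends of $e$ by $\zeta_e$ in total, and changes no other degree. So all degrees outside $U$ become $ps$. An edge lies on fewer than $3s$ of the paths, so its weight changes by at most $6\tau/p^3\leq\sigma/2$.

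Now give weight zero to the edges meeting $U$, and multiply all weights by $d/(ps)\leq1-\sigma/2$. We obtain a weighting of $J$ with values in $[0,1]$, degrees at most $d$, and total weight at least $d2^{s-1}-2s|U|$. By the integrality of maximum flows, $J$ has a subgraph of maximum degree at most $d$ with at least this many edges. Split it into $d$ matchings by K\H{o}nig's theorem, and apply Lemma~\ref{lem:aug} to each. This gives perfect matchings $M_i$. Let $R_i$ consist of the edges which $M_i$ retains from the $i$-th matching. Then
\begin{equation}\label{eq:cell}
\mathbb E\Big[\sum_i|M_i\setminus R_i|\Big]=O(s^3)\,\mathbb E[|U|]=O\big(s^42^se^{-\tau^2s}\big)\leq\eta2^{s-1}.
\end{equation}

Finally, we symmetrise. Apply a uniformly random automorphism of $\cQ^s$ to $J$ before this procedure and its inverse afterwards, and permute the indices $i$ uniformly at random. Now (M1) follows from \eqref{eq:cell}. Moreover, $\mathbb P[e\in R_i]$ does not depend on $e$ or $i$, and lies between $(1-\eta)/s$ and $1/s$. As $p-d/s\geq\sigma/2$, we obtain (M2).
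\end{proof}

\section{Virtual Hamilton cycles}\label{sec:virtual}

In this section, $p\geq\sigma$ and $G\sim\cQ^n_p$, and $d$ is as in Lemma~\ref{lem:cell}.

\subsection{Cells, types and colours}\label{sec:cells}

Let $\ell:=m\lfloor n/m^2\rfloor$. Partition the directions into $\ell$ \emph{blocks} of size $m$ or $m+1$, and collect the blocks into \emph{groups} of $m$ blocks each. A \emph{cell} is a fibre of a block, so the cells partition $E(\cQ^n)$. Note that a fibre of a group has $\tO(1)$ vertices in any ball of constant radius.

Let $\pi\colon\mathbb F_2^n\to\mathbb F_2^\ell$ record the parity of a vertex in each block. Colour $\cQ^\ell$ using the standard colouring for each group, and call these $\ell$ colours \emph{types}. The map $\pi$ sends each cell onto an edge of $\cQ^\ell$, and we give the cell the type of that edge. Every vertex lies in exactly one cell of each type.

Apply Lemma~\ref{lem:cell} independently to the restriction of $G$ to each cell. A \emph{colour} is a pair $c=(\theta,i)$, where $\theta$ is a type and $i\in[d]$. Its \emph{mate} is $c':=(\theta',i)$, where $\theta'$ is the mate of $\theta$. We call the cells of type $\theta$ the \emph{$c$-cells}, and the fibres of the group of $\theta$ the \emph{$c$-fibres}. The number of colours is
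\begin{equation}\label{eq:colours}
\ell d\geq(n-m^2)(p-\sigma/2-1/m)\geq(p-\sigma)n.
\end{equation}

Let $M_c$ be the union of the matchings $M_i$ over all $c$-cells. This is a perfect matching of $\cQ^n$. The edges of the corresponding sets $R_i$ are the \emph{$c$-edges}. An edge of $G$ is \emph{free} if it is not a $c$-edge for any $c$. The terms `$c$-edge' and `free' always refer to this initial choice, whereas the matchings $M_c$ will change. Each edge of $M_c$ is designated either \emph{real} or \emph{virtual}. Initially, the real edges of $M_c$ are the $c$-edges.

\subsection{Joining the cycles}\label{sec:join}

We treat each pair of mates $\{c,c'\}$ as follows. A cycle of $M_c\cup M_{c'}$ stays in one $c$-fibre $\Phi$, and its image under $\pi$ runs around a basic cycle of $\cQ^\ell$. So it meets all $2^m$ of the equally sized classes into which $\pi$ divides $\Phi$.

In every $c$-fibre $\Phi$, choose an even vertex $x_\Phi$ uniformly at random, independently of all other choices, and let $Z_\Phi$ be its class. This set of even vertices is a coset of a subspace which has a basis of vectors of weight two. Using a Gray code, join the vertices of $Z_\Phi$ by an auxiliary path in which consecutive vertices are at distance two. Similarly, list the $c$-fibres as $\Phi_1,\Phi_2,\dots$ with $\Phi_{i+1}=\Phi_i+a_i$ for some directions $a_i$. Add an auxiliary edge from $x_{\Phi_i}$ to $x_{\Phi_i}+a_i+b$, where $b$ is a fixed direction of the $c$-fibres.

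The auxiliary graph $T$ so obtained is a union of four matchings. Go through these matchings in turn. For each auxiliary edge $xy$, exchange the edges of $M_c$ at $x$ and $y$ if they lie on different cycles. Since $M_c\cup M_{c'}\cup T$ was connected, we end with a Hamilton cycle of $\cK$. The partner of an odd vertex has moved at most four times, each time by distance two, so all edges have length at most $9$. We declare all edges of $M_c$ which meet $V(T)$ to be virtual.

\begin{lemma}\label{lem:sparse}
For each fixed $r$, with probability at least $1-2^{-n}$ every ball of radius $r$ now meets $\tO(n)$ virtual edges, counted over all colours.
\end{lemma}

\begin{proof}
Fix a vertex $o$. For each cell, consider the event that one of its initial virtual edges meets $B(o,r)$. For each pair of mates and each of its fibres $\Phi$, consider the event that $Z_\Phi$ meets $B(o,r+11)$. These events are independent. A given vertex lies in $Z_\Phi$ with probability at most $2^{1-m}\leq\eta$, so by (M1) the probabilities of the events sum to at most $n^{O(1)}\eta\leq1$. The probability that at least $n$ of them occur is therefore at most $1/n!$. Every virtual edge meeting $B(o,r)$ is due to one of these events, and each event accounts for $\tO(1)$ such edges. Now take a union bound over $o$.
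\end{proof}

\subsection{Gadgets}

\begin{definition}
A \emph{bridge} over a $c$-edge $xx'$ consists of a path $zxx'z'$ and its translate by a direction $a$, each formed by a $c'$-edge, a $c$-edge and a $c'$-edge in this order, together with the four edges in direction $a$ between them. These four edges are called \emph{rungs} and must be free. The \emph{squares of the bridge} are those on $\{z,x,x+a,z+a\}$ and $\{z',x',x'+a,z'+a\}$.

A \emph{$c$-gadget for $uv\in E(\cK)$} consists of a $(u,v)$-path $P$ and a bridge over each $c$-edge of $P$. The edges of $P$ must be alternately free edges and $c$-edges, the first and last being free. The translated paths must avoid $V(P)$, and all squares of all the bridges must be vertex-disjoint.
\end{definition}

\begin{lemma}\label{lem:gadget}
For each fixed $r\in\mathbb N$, the following holds with probability at least $1-2^{-n}$. For every colour $c$ and every matching $N\subseteq\cK$ of size $\lceil n^{0.3}\rceil$ within a ball of radius $r$, there are at least $n^{1.2}$ edge-disjoint $c$-gadgets for edges of $N$, each with at most $100r$ edges.
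\end{lemma}

\begin{proof}
There are at most $4^n$ choices for $c$, $N$ and the centre $o$ of the ball. Fix one. Each $c$-fibre meets $\tO(1)$ edges of $N$. So we can choose $t:=\lceil n^{1/4}\rceil$ edges $u_iv_i\in N$ such that no $c$-fibre meets two of them.

Let $K$ be the union of the group of $c$ and all blocks in which some $u_i$ or $v_i$ differs from $o$. Let $A$ contain one direction from each remaining block, so that $|A|\geq n/(2m)$. The \emph{height} of a vertex is the set of directions outside $K$ in which it differs from $o$. Its \emph{shadow} is the vertex of empty height which agrees with it on $K$. We only use vertices whose height is contained in $A$. The height of an edge is the union of the heights of its ends. A cell whose block is outside $K$ contains at most one edge between such vertices. Hence
\begin{equation}\label{eq:height}
\text{edges which lie in the same cell have the same height.}
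\end{equation}

\textbf{One trial.} Let $uv$ be one of the chosen edges, and let $D\subseteq A$ have size $11r$. We try to build a gadget for $uv$ using the directions in $D$.

Take a shortest $(u,v)$-path in $\cQ^n$. Each of its edges which lies in a $c$-cell forms one \emph{segment}. Replace each other edge $yy'$ by the three segments
\[yx,\qquad xyy'x',\qquad x'y',\]
where $yx$ and $y'x'$ are edges of $c$-cells with different directions. The middle segment is an induced path. Its edges lie in three different cells, since $y$ and $y'$ lie in different $c$-cells. We obtain a $(u,v)$-walk made of an odd number $2h-1\leq6r$ of segments, the first and last of which are single edges of $c$-cells.

Choose distinct $a_1,\dots,a_h\in D$ and put $a_{h+i}:=a_i$ for $i\in[h]$. Translate the $i$-th segment by $a_1+\dots+a_i$. These $2h-1$ vectors are distinct and non-zero, and $a_1+\dots+a_{2h}=0$. So edges in directions $a_1,\dots,a_{2h}$ join $u$, the translated segments and $v$ into a path $P$. The edges of $P$ lie in distinct cells, and those in $c$-cells are exactly the ones in even positions. There are at most $8r$ of the latter. Assign to each of them its own direction from $D\setminus\{a_1,\dots,a_h\}$.

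Expose the cells containing edges of $P$, and the $c'$-cells through the inner vertices of $P$. Let $\mathcal E$ be the event that the edges of $P$ are alternately free edges and $c$-edges, and that every inner vertex lies in a $c'$-edge. By (M1) and (M2),
\[\mathbb P[\mathcal E]\geq(2m)^{-16r-1}-O(\eta)\geq m^{-O(1)}.\]
Suppose that $\mathcal E$ holds. No $c'$-edge joins two inner vertices of $P$, since these would have the same height and so be consecutive on $P$. Thus the $c'$-edges at the inner vertices are pairwise disjoint. Each $c$-edge of $P$, with its assigned direction, now determines the seven further edges needed for a bridge. By \eqref{eq:height}, they lie in unexposed cells, and different bridges use different cells. The seven edges of one bridge also lie in distinct cells, as a $c$-edge has its ends in different $c'$-cells. By (M2), the trial produces a gadget with probability at least $m^{-O(1)}$. This gadget has at most $16r+1+9\cdot8r\leq100r$ edges.

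\textbf{Independent trials.} Every cell which the trial might expose contains an edge whose height is a non-empty subset of $D$. Heights of size one arise only from the first two and last two edges of $P$, and from $c'$-edges at the first and last segments. These edges have directions in $A$ or in the group of $c$, and the shadows of their ends lie in the $c$-fibre of $u$ or of $v$. By \eqref{eq:height}, trials with sets $D$ and $D'$ therefore depend on disjoint sets of cells in each of two cases: if $D\cap D'=\varnothing$, or if $|D\cap D'|=1$ and the trials are for different edges $u_iv_i$.

Let $q:=\lfloor|A|/(22r)\rfloor$, and identify a subset of $A$ with $[11r]\times[2q]$. For $i\in[t]$ and $j\in[q]$, run a trial for $u_iv_i$ with the set $\{(x,j+ix):x\in[11r]\}$. Sets with the same $i$ are disjoint, and any two sets share at most one element. So these $tq$ trials are independent, and the gadgets they produce are edge-disjoint. The expected number of successes is at least $tqm^{-O(1)}\geq n^{1.24}$. By Lemma~\ref{lem:conc}, there are at least $n^{1.2}$ successes except with probability at most $e^{-n^{1.2}}$, which suffices for the union bound.
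\end{proof}

\section{Hamilton cycles in randomly perturbed subgraphs of the hypercube}\label{sec:pert}

\begin{proof}[Proof of Theorem~\ref{thm:pert}]
We may assume that $p\geq\sigma$. Let $r$ be a sufficiently large absolute constant.

\medskip
\textbf{Step 1: Properties of the random graph.}
Carry out the construction of Section~\ref{sec:virtual}. We claim that, with probability $1-e^{-\Omega(n)}$, the conclusion of Lemma~\ref{lem:sparse} holds for radius $202r$, that of Lemma~\ref{lem:gadget} holds for radius $r$, and
\begin{enumerate}[label=$(\mathrm{D}\arabic*)$]
\item every ball of radius $r$ contains $\tO(1)$ vertices $x$ with $d_G(x)\leq(p-\sigma/2)n$;
\item if $p\geq1-1/\sqrt2+\eps$, then no two vertices of degree at most $2\sqrt n$ in $G$ are within distance $r$.
\end{enumerate}
Indeed, vertices of equal parity have independent degrees. By Lemma~\ref{lem:conc}, the probability that some ball of radius $r$ contains $\lceil\sigma^{-3}\rceil$ vertices of equal parity with the degrees in (D1) is at most $2^n(2n^re^{-\sigma^2n/2})^{\sigma^{-3}}\leq2^{-n}$. Two vertices lie on at most one common edge, so (D2) fails with probability at most
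\[2^nn^r\big(n^{2\sqrt n}(1-p)^{n-1-2\sqrt n}\big)^2=e^{-\Omega(n)}.\]
From now on we assume these properties, and the argument is deterministic.

\medskip
\textbf{Step 2: The invariants.}
Let $H$ and $k$ be as in the theorem. By \eqref{eq:colours}, we may keep $\lfloor k/2\rfloor$ pairs of mates and, if $k$ is odd, one further \emph{unpaired} colour. Discard all other colours. We will eliminate the virtual edges while maintaining the following.
\begin{enumerate}[label=$(\mathrm{H}\arabic*)$]
\item Each $M_c$ is a perfect matching of $\cK$, and each pair of mates forms a Hamilton cycle.
\item The real edges of the $k$ matchings are distinct edges of $H$.
\end{enumerate}
An edge of $H$ is \emph{unused} if it is not currently a real edge of any of these matchings. If a vertex $x$ lies in $\nu(x)$ virtual edges, then the number of unused edges at $x$ is
\begin{equation}\label{eq:unused}
d_H(x)-k+\nu(x)\geq\nu(x).
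\end{equation}
An edge becomes \emph{spoilt}, permanently, when it joins or leaves the set of real edges of some $M_c$. This includes the changes in Section~\ref{sec:join}, but discarding a colour spoils nothing. A gadget is \emph{available} if it has at most $100r$ edges, none of them spoilt.

\medskip
\textbf{Step 3: Two operations.}
Let $uv$ be a virtual edge of $M_c$.

First suppose that $uv$ has an available $c$-gadget, with path $P$. In $M_c$, replace $uv$ and the $c$-edges of $P$ by the free edges of $P$. If $c$ is unpaired, we stop here. Otherwise, consider the union of the new $M_c$, of $M_{c'}$ and of the squares of the bridges. In this graph the ends of each deleted $c$-edge are joined through its bridge, and hence $u$ is joined to $v$. So the graph is connected, and Lemma~\ref{lem:merge} restores (H1) by inserting some rungs into $M_{c'}$. All inserted edges were unused, and we declare them real. We have removed $uv$, affected no other virtual edge, and spoilt only edges of the gadget.

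For the second operation, let $uw$ be an unused edge, and put
\[w':=M_c(w),\qquad z:=M_{c'}(w),\qquad z':=M_c(z).\]
The \emph{$(u,c,w)$-move} replaces $uv$, $ww'$ and $zz'$ in $M_c$ by the real edge $uw$ and the virtual edges $zv$ and $w'z'$. We say that it \emph{disturbs} $w'$, $z$ and $z'$. If $c$ is unpaired, the move instead replaces $uv$ and $ww'$ by the real edge $uw$ and the virtual edge $w'v$, and it disturbs only $w'$. The move is \emph{legal} if it does not disturb $u$. A legal move preserves (H1) and (H2): for paired $c$, it cuts the edge $wz$ out of the Hamilton cycle and reinserts it between $u$ and $v$. Observe that
\begin{equation}\label{eq:three}
\text{for fixed $u$ and $c$, each vertex is disturbed for at most three choices of $w$.}
\end{equation}

\medskip
\textbf{Step 4: Rounds.}
We proceed in rounds. Each round selects a virtual edge $u_0v_0$ and has the following properties.
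\begin{enumerate}[label=$(\mathrm{R}\arabic*)$]
\item The virtual edges after the round are among those before it, and exclude the selected edge.
\item The round spoils $O(1)$ edges, all within $B(u_0,101r)$.
\end{enumerate}
It suffices to show that a round is possible whenever a virtual edge remains. By (R1), at the start of a round all edges have length at most $9$. Each edge spoilt in Section~\ref{sec:join} shares its colour and its even end with a virtual edge created there. So Lemma~\ref{lem:sparse}, (R1) and (R2) show that
\begin{equation}\label{eq:spoilt}
\text{every ball of radius $101r$ contains $\tO(n)$ spoilt edges.}
\end{equation}

If some virtual edge has the same ends as an unused edge, then the round consists of declaring it real. Assume that this is not the case. Call a vertex \emph{tight} if it has fewer than $n^{0.4}$ unused edges at the start of the round. By \eqref{eq:unused}, a tight vertex $x$ satisfies $\nu(x)<n^{0.4}$ and $d_G(x)<k+n^{0.4}$. By (D1), each ball of radius $r$ has $\tO(1)$ tight vertices. Select a virtual edge $u_0v_0$, if possible with no tight end, and let $c$ be its colour.

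Call the selected edge, and every virtual edge created during the round, \emph{active}. An \emph{active end} is an end of an active edge, considered together with the colour of that edge. A move at an active end eliminates that end, and it creates new active ends only at the disturbed vertices. We will make at most $18$ moves, each of which at most triples the maximum length of an edge. As $r$ is large, all vertices involved in these moves, for any of the possible choices, lie in $B(u_0,r/2)$.

\medskip
\textbf{Step 5: Leaving the tight vertices.}
We first make at most four moves, after which there are at most $14$ active ends, none at a tight vertex. There is nothing to do unless the selected edge has a tight end $u$. By \eqref{eq:unused}, there is an unused edge $uw$.

\emph{Case 1: $k<\sqrt n$.} By (D2), no other vertex within distance $r$ of $u$ is tight. The $(u,c,w)$-move is legal, since otherwise a virtual edge would have the same ends as the unused edge $uw$. We make this move.

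\emph{Case 2: $k\geq\sqrt n$.} By our selection rule, every virtual edge had a tight end at the start of the round. Hence $\tO(n^{0.4})$ virtual edges meet $B(u,2)$. We choose a colour $\tilde c$ such that, writing $\tilde w:=M_{\tilde c}(u)$,
\begin{enumerate}[label=$(\mathrm{\roman*})$]
\item neither $\tilde c$ nor its mate (if kept) has a virtual edge meeting $B(u,2)$;
\item $\tilde w$ is not tight, and the $(u,c,\tilde w)$-move would disturb no tight vertex;
\item the $(u,\tilde c,w)$-move would disturb no tight vertex.
\end{enumerate}
Condition (i) excludes $\tO(n^{0.4})$ colours, including $c$ and its mate. The remaining colours have distinct vertices $\tilde w$, so by \eqref{eq:three} condition (ii) excludes $\tO(1)$ of them. Given (i), a vertex disturbed in (iii) is joined to $w$ by a path of one or two real edges, the first of which has colour $\tilde c$ or its mate. Two vertices of $\cQ^n$ are joined by at most two paths of length at most two, so (iii) also excludes $\tO(1)$ colours. As $k\geq\sqrt n$, a suitable $\tilde c$ exists.

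Declare the edge $u\tilde w$ of $M_{\tilde c}$ virtual, so that the edge $u\tilde w$ of $H$ becomes unused. Then make the moves in (ii) and (iii). They concern different pairs of mates, and they are legal because $u$ is tight. Now $u$ carries no active end, the number of active ends has grown by at most six, and no new active end is at a tight vertex. If the other end of the selected edge is tight too, repeat this argument there, using \eqref{eq:unused} again to find an unused edge.

\medskip
\textbf{Step 6: Removing the active edges.}
At most three colours have active edges. For each of them, call an edge of $\cK$ within $B(u_0,r)$ \emph{hard} if it does not have $\log n$ edge-disjoint available gadgets of that colour. There is no matching of $\lceil n^{0.3}\rceil$ hard edges. Indeed, by Lemma~\ref{lem:gadget} and \eqref{eq:spoilt}, its edges would have $n^{1.2}-\tO(n)$ edge-disjoint available gadgets between them. Taking maximal matchings, we find a set $Y$ of $O(n^{0.3})$ vertices which meets all hard edges for these colours.

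List the present active ends. For each in turn, if it is still active, make a legal move at it which disturbs no vertex of $Y$. This is possible by \eqref{eq:three}, since its vertex has at least $n^{0.4}-O(1)$ unused edges. Afterwards there are $O(1)$ active edges, and they avoid $Y$, so none is hard. Remove them one at a time using gadgets. Only $O(1)$ edges are spoilt after $Y$ is chosen, so a gadget is available each time. This completes a round satisfying (R1) and (R2).

When no virtual edge remains, (H1) and (H2) show that $H$ has property $\HM k$.
\end{proof}

\section{Hamilton cycles in faulty hypercubes}\label{sec:fault}

\begin{proof}[Proof of Theorem~\ref{thm:fault}]
Let $j:=\Delta(F)\leq n/\log^3n$. By Theorem~\ref{thm:dec}, we may assume that $j\geq1$. Let $s:=2\lceil6\log n\rceil$. Set aside $j$ \emph{spare} directions, and let $a$ be one of them. Partition the other directions into \emph{groups} of size $s$ or $s+2$, together with one group of size $1$ if $n-j$ is odd.

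Label the edges in spare directions as \emph{spare}. Use the standard colouring for each group of even size, and a single unpaired colour for the group of size $1$. The \emph{fibre of an edge} with a non-spare direction is the fibre of its group which contains it. If opposite edges of a square have equal labels, then a \emph{swap} interchanges the two labels on the square. Swaps keep each colour a perfect matching and keep the spare edges $j$-regular.

\medskip
\textbf{Step 1: Making the faulty edges spare.}
We process the edges of $F$ with non-spare directions one at a time. A vertex is \emph{marked} if it lies in an edge of $F$ or in a square swapped so far. Each edge of $F$ will account for at most $12$ marked vertices, all within distance $4$ of both its ends. Thus every ball of radius $2s$ has at most $12n/\log^3n$ marked vertices. We maintain the following.
\begin{enumerate}[label=$(\mathrm{F}\arabic*)$]
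\item The processed edges of $F$ are spare, and all other edges of $F$ have their original labels.
\item A spare edge outside $F$ and an adjacent edge of $F$ never have the same fibre.
\item The vertices of each basic cycle lie on a single cycle formed by its two colours.
\end{enumerate}

Let $e=uv$ be the next edge. There are $j$ spare edges at $u$, of which at most $j-1$ lie in $F$. So we can choose spare edges $uu'$ and, similarly, $vv'$ outside $F$. The four vertices $u,u',v,v'$ are distinct. There are at least $n/(2s)$ groups of even size. In only $O(n/\log^2n)$ of them does $u'$, $v'$ or a marked vertex of $B(u,2s)$ differ from $u$. Let $D$ be any other group of even size, and let $b\in D$. Every edge in $B(u,2s)$ with an end which differs from $u$ on $D$ has its original label and is not in $F$. We can therefore make the following swaps.
\begin{enumerate}[label=$(\mathrm{S}\arabic*)$]
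\item For each $x\in\{u,v\}$ such that the direction of $xx'$ is not spare, swap the square through $xx'+b$ and $xx'+b+a$. If both swaps occur, then $u,u',v,v'$ agree in direction $a$, so the two squares are disjoint. Now $uu'+b$ and $vv'+b$ are spare.
\item For each $x\in\{u,v\}$, swap the square through $xx'$ and $xx'+b$. Now the edges in direction $b$ at $u$ and $v$ are spare.
\item Swap the square through $e$ and $e+b$. Now $e$ is spare.
\end{enumerate}
These squares use at most $12$ vertices, and their only edge in $F$ is $e$. So (F1) holds. Any new spare edge outside $F$ which meets an edge of $F$ is an edge in direction $b$ at $u$, $u'$, $v$ or $v'$. No edge of $F$ at these vertices has its direction in $D$, so (F2) holds.

For (F3), consider the edges other than $e$ which lose a colour. They are $e+b$, the translates of $uu'$ and $vv'$ swapped in (S1), and the four edges in direction $b$. Their fibres are pairwise distinct. For the last four, this is because $u,u',v,v'$ are distinct and agree on $D$. For the others, it follows from (F2), since a fibre containing both $uu'$ and $vv'$ would contain $e$. By the choice of $D$, none of these fibres contains $e$, and all their edges had their original labels before (S1). So, whenever a swap removes two edges of a paired colour, one of them lies on an intact basic cycle which does not contain the other. Each such exchange merges two cycles, and (F3) is preserved.

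\medskip
\textbf{Step 2: Joining the fibres.}
Consider all triples consisting of a pair of mates $\{c,c'\}$, a fibre $\Phi$ of their group, and a direction $b$ outside this group. For each triple we choose a vertex $x\in\Phi$, so that $B(x,4)$ contains no marked vertex and the balls $B(x,4)$ are pairwise disjoint. To see that this is possible, note that each triple has at least $2^s-n(s+3)^4\geq n^{11}$ candidates satisfying the first condition. Each vertex is a candidate for at most $n^2$ triples, so each candidate conflicts with at most $n^{10}$ others. Thus Lemma~\ref{lem:alon} applies.

Fix a triple and its vertex $x$. All edges in $B(x,4)$ have their original labels. Let $xy$ be the edge of colour $c$ at $x$, and let $S$ be the square through $xy$ and $xy+b$. If $b$ is spare, \emph{reserve} $S$ for $\{c,c'\}$.

Otherwise, swap $S$, and do the following for each $g\in\{xy,\ x(x+b)\}$ whose original colour is paired. Take the path of length five on the basic cycle of $g$ which has $g$ as its middle edge. Each of the two end edges of this path forms a square with its translate by $a$. Reserve these two squares for the pair of mates to which $g$ belonged. The fibres of the two edges $g$ meet only in $x$, so all reserved squares are disjoint from each other and from $S$. They lie in $B(x,4)$.

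Once this is done for all triples, consider the union of a pair of mates and the squares reserved for it. Whenever a swap in this step removed two edges from the pair, one of them was an edge $g$ as above. The ends of $g$ are still joined, through the reserved squares and the translated path. The swap also inserted the other two edges of $S$, so all four vertices of $S$ lie in one component. By (F3), each fibre of the group therefore lies in one component. Any two adjacent fibres are joined by a square $S$, so the union is connected.

Apply Lemma~\ref{lem:merge} to each pair of mates. The reserved squares are disjoint, and the edges inserted are spare edges outside $F$. We obtain $n-j$ edge-disjoint perfect matchings of $\cQ^n\setminus F$ in which every pair of mates forms a Hamilton cycle.
\end{proof}

\section{Hitting time results}\label{sec:hit}

\subsection{Proof of Theorem~\ref{thm:hit}}\label{sec:deduce}

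Give the edges of $\cQ^n$ independent uniform weights in $[0,1]$, and let $G(p)$ consist of the edges of weight at most $p$. Then $G(p)\sim\cQ^n_p$, and these graphs run through the $\cQ^n$-process. Let $p^*:=1-2^{-\log^4n}$. We consider three ranges of $p$.

The $2^{n-1}$ even vertices are isolated in $G(2/5)$ independently, each with probability $(3/5)^n$. So a.a.s.\ $\delta(G(p))=0$ for all $p\leq2/5$, and there is nothing to prove in this range.

Next, choose $2/5=p_0<\dots<p_n=p^*$ equally spaced, and let $t:=\lceil10\sigma n\rceil$. Fix $i$ and a vertex $x$. With probability at least $2^{-t\log^4n}/2=2^{-o(n)}$, the first $t$ edges at $x$ are absent from $G(p_i)$ and at most $\lceil p_i(n-t)\rceil$ of the others are present. In this case $x$ has degree at most $(p_i-2\sigma)n$. By independence over the even vertices, a.a.s.\ $\delta(G(p_i))\leq(p_i-2\sigma)n$ for all $i$. Also, a.a.s.\ every $G(p_i)$ satisfies the conclusion of Theorem~\ref{thm:pert} with $\eps=1/10$. For $p_i\leq p\leq p_{i+1}$ we then have
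\[\delta(G(p))\leq(p_{i+1}-2\sigma)n\leq(p_i-\sigma)n.\]
Applying that conclusion to $G(p_i)$, with $H=G(p)$ and $k=\delta(G(p))$, settles this range.

Finally, a ball of radius $30\log n$ contains $2^{O(\log^2n)}$ edges. The probability that some such ball has at least $n/\log^3n$ edges missing from $G(p^*)$ is at most
\[2^n\big(2^{O(\log^2n)-\log^4n}\big)^{n/\log^3n}=o(1).\]
So a.a.s.\ Theorem~\ref{thm:fault} applies to $F=\cQ^n\setminus G(p)$ for all $p\geq p^*$ simultaneously. \qed

\subsection{Proof of Theorem~\ref{thm:dir}}

Divide the arcs of $\vec\cQ^n$ into two \emph{sheets}, according to the parity of their tails. Ignoring orientations, each sheet is a copy of $\cQ^n$. A spanning subdigraph is then a pair of graphs, and $\delta^0$ is the smaller of their minimum degrees. A directed Hamilton cycle is a pair of perfect matchings, one in each sheet, whose union is a single cycle.

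All our operations keep each colour a perfect matching. We therefore run the same proofs with $k$ pairs of mates, placing two mates in different sheets. Each sheet then has $k$ colours, and each colour takes its real edges from its own sheet. We list the changes.

\medskip
\textbf{Faulty arcs.} We show that, if a set $F$ of arcs satisfies the hypothesis of Theorem~\ref{thm:fault}, then $\vec\cQ^n\setminus F$ has $n-j$ arc-disjoint directed Hamilton cycles, where $j$ is the largest degree of $F$ in either sheet. For $j=0$ this is Theorem~\ref{thm:dec}.

Otherwise, use the same $j$ spare directions in both sheets, and groups of size $s$ or $s+1$. Obtain the colours and basic cycles from the directed decompositions in Theorem~\ref{thm:dec}. Marked vertices are common to both sheets, and (F2) is required for edges in the same sheet. In Step~1, the swaps for $e$ take place in the sheet of $e$. In Step~2, the square $S$ lies in the sheet of $c$. So do the reserved squares, because the end edges of each path of length five have the colour of its middle edge. The argument is otherwise unchanged.

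\medskip
\textbf{Colours and gadgets.} We next prove the analogue of Theorem~\ref{thm:pert}. Here each arc is kept with probability $p$, we use $\delta^0$ in place of $\delta$, and we find $k$ arc-disjoint directed Hamilton cycles. Carry out Section~\ref{sec:cells} independently in the two sheets, with the same cells and types. The mate of $(\theta,i)$ in one sheet is $(\theta',i)$ in the other. This gives $\ell d\geq k$ pairs, and Section~\ref{sec:join} applies as written.

In a $c$-gadget, the path $P$ lies in the sheet of $c$ and the rungs lie in the sheet of $c'$. In the proof of Lemma~\ref{lem:gadget}, a $c'$-edge might now have the same ends as an edge of $P$. We add to $\mathcal E$ the requirement that this does not happen. The sheets are independent, so
\[\mathbb P[\mathcal E]\geq(2m)^{-16r-1}\big(1-O(\eta)-O(1/m)\big),\]
and the rest of that proof is unchanged.

\medskip
\textbf{Moves.} In Section~\ref{sec:pert}, we define unused edges and tightness separately for each sheet. An end of a virtual edge counts as tight if its vertex is tight in the sheet of its colour. Property (D1) and equation \eqref{eq:unused} hold in each sheet. The calculation for (D2) applies to any two distinct pairs consisting of a vertex and a sheet, including two with the same vertex. In Case~2 of Step~5, we choose $\tilde c$ among the $k$ colours in the sheet of $c$. Each tight vertex still excludes $O(1)$ colours in (ii) and (iii).

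In Case~1 of Step~5 there is one new possibility: the $(u,c,w)$-move may be illegal because $M_{c'}(u)=w$. By the strengthened form of (D2), no vertex within distance $r$ of $u$, including $u$ itself, is tight in the sheet of $c'$. Declare the edge $uw$ of $M_{c'}$ virtual and active, and make a legal $(u,c',\bar w)$-move, which exists by \eqref{eq:three}. Now $M_{c'}(u)=\bar w\neq w$ and $M_c$ is unchanged, so we can make the $(u,c,w)$-move. After these two moves there are at most eight active ends, and none is tight. Step~6 is unchanged.

\medskip
Finally, the deduction in Section~\ref{sec:deduce} applies to these two directed results. Its upper bounds on the minimum degree need only be checked in one sheet, and its bound on the number of missing edges in a ball holds equally for arcs. \qed

\begin{thebibliography}{99}

\bibitem{AKS} M.~Ajtai, J.~Koml\'os and E.~Szemer\'edi, First occurrence of Hamilton cycles in random graphs, \emph{Cycles in graphs}, North-Holland (1985), 173--178.

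\bibitem{Al} N.~Alon, The linear arboricity of graphs, \emph{Israel J. Math.} \textbf{62} (1988), 311--325.

\bibitem{ABS} B.~Alspach, J.-C.~Bermond and D.~Sotteau, Decomposition into cycles I: Hamilton decompositions, \emph{Cycles and rays}, Kluwer (1990), 9--18.

\bibitem{An} M.~Anastos, Linear-length cycles in the supercritical percolated hypercube, arXiv:2611.05634 (2026).

\bibitem{ADEKKL} M.~Anastos, S.~Diskin, J.~Erde, M.~Kang, M.~Krivelevich and L.~Lichev, Nearly spanning cycle in the percolated hypercube, preprint (2025).

\bibitem{AuS} J.~Aubert and B.~Schneider, D\'ecomposition de la somme cart\'esienne d'un cycle et de l'union de deux cycles hamiltoniens en cycles hamiltoniens, \emph{Discrete Math.} \textbf{38} (1982), 7--16.

\bibitem{B84} B.~Bollob\'as, The evolution of sparse graphs, \emph{Graph theory and combinatorics}, Academic Press (1984), 35--57.

\bibitem{B90} B.~Bollob\'as, Complete matchings in random subgraphs of the cube, \emph{Random Structures Algorithms} \textbf{1} (1990), 95--104.

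\bibitem{BF} B.~Bollob\'as and A.~M.~Frieze, On matchings and Hamiltonian cycles in random graphs, \emph{Random graphs '83}, North-Holland (1985), 23--46.

\bibitem{CMP} C.~J.~Casselgren, K.~Markstr\"om and L.~A.~Pham, Restricted extension of sparse partial edge colorings of hypercubes, arXiv:1711.01073 (2017).

\bibitem{CL} M.~Y.~Chan and S.-J.~Lee, On the existence of Hamiltonian circuits in faulty hypercubes, \emph{SIAM J. Discrete Math.} \textbf{4} (1991), 511--527.

\bibitem{CEGKO} P.~Condon, A.~Espuny D\'iaz, A.~Gir\~ao, D.~K\"uhn and D.~Osthus, Hamiltonicity of random subgraphs of the hypercube, arXiv:2007.02891 (2020).

\bibitem{FKL} A.~Ferber, G.~Kronenberg and E.~Long, Packing, counting and covering Hamilton cycles in random directed graphs, \emph{Israel J. Math.} \textbf{220} (2017), 57--87.

\bibitem{Fi} J.~Fink, Perfect matchings extend to Hamilton cycles in hypercubes, \emph{J. Combin. Theory Ser. B} \textbf{97} (2007), 1074--1076.

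\bibitem{Fr} A.~M.~Frieze, An algorithm for finding Hamilton cycles in random directed graphs, \emph{J. Algorithms} \textbf{9} (1988), 181--204.

\bibitem{Ha} L.~H.~Harper, Optimal assignments of numbers to vertices, \emph{J. Soc. Indust. Appl. Math.} \textbf{12} (1964), 131--135.

\bibitem{KKO} F.~Knox, D.~K\"uhn and D.~Osthus, Edge-disjoint Hamilton cycles in random graphs, \emph{Random Structures Algorithms} \textbf{46} (2015), 397--445.

\bibitem{KS} M.~Krivelevich and W.~Samotij, Optimal packings of Hamilton cycles in sparse random graphs, \emph{SIAM J. Discrete Math.} \textbf{26} (2012), 964--982.

\bibitem{KO} D.~K\"uhn and D.~Osthus, Hamilton decompositions of regular expanders: applications, \emph{J. Combin. Theory Ser. B} \textbf{104} (2014), 1--27.

\bibitem{Mo} R.~Motwani, Average-case analysis of algorithms for matchings and related problems, \emph{J. ACM} \textbf{41} (1994), 1329--1356.

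\bibitem{St} R.~Stong, Hamilton decompositions of directed cubes and products, \emph{Discrete Math.} \textbf{306} (2006), 2186--2204.

\end{thebibliography}

\end{document}
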